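\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Curvature estimates for all $k$]{Global Curvature Estimates for $\sigma_k$ Curvature Equations\\ for All $k$ and Dini Right-Hand Sides}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 35J60; Secondary 35B45, 53C42}
\keywords{$\sigma_k$-curvature equations, global curvature estimates, Dini continuity, multi-point maximum principle}

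\begin{abstract}
We prove the global curvature estimate for closed embedded $k$-convex hypersurfaces in $\R^{n+1}$ satisfying $\sigma_k(\kappa)=f(X,\nu)>0$, for every $1\le k\le n$. This answers a question of Guan, Li and Li, including the range $3\le k<n/2$. Star-shapedness is replaced by a general $C^1$ bound, and $f$ need only be Dini continuous. The Dini condition is optimal. If $f$ is merely bounded between two positive constants, we obtain a $C^{1,\alpha}$ estimate. The proof does not differentiate the equation. It rests on a lower bound for the variance of a probability measure on the hypersurface in terms of the depth of its barycenter.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be the boundary of a bounded $C^2$ domain $\Omega\subset\R^{n+1}$, $n\ge2$. We write $\nu$ for the outer unit normal, $h$ for the second fundamental form and $\kappa=(\kappa_1,\dots,\kappa_n)$ for the principal curvatures, which are positive on spheres. This paper concerns the equation
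\begin{equation}\label{eq:main}
 \sigma_k(\kappa(X))=f(X,\nu(X))>0,\qquad X\in M,
\end{equation}
for the elementary symmetric polynomial $\sigma_k$ of degree $k$. It is elliptic when $M$ is \emph{$k$-convex}, that is, when $\kappa$ lies everywhere in
\[
 \Gamma_k=\{\lambda\in\R^n:\sigma_1(\lambda)>0,\dots,\sigma_k(\lambda)>0\}.
\]

For $k=n$ and $f=f(\nu)$, equation \eqref{eq:main} is the Minkowski problem; see Nirenberg \cite{Ni} and Cheng--Yau \cite{CY}, and Guan--Guan \cite{GG} for other values of $k$. Caffarelli--Nirenberg--Spruck \cite{CNS4} treated star-shaped solutions with $f=f(X)$. The curvature measure problem leads to a function $f$ that is linear in $\nu$, and was studied by Guan--Lin--Ma \cite{GLM} and Guan--Li--Li \cite{GLL}. In \cite[Remark~3.5]{GLL} the latter authors asked whether a $C^1$ bound for a closed $k$-convex solution implies a curvature bound for general $f(X,\nu)$.

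Guan--Ren--Wang \cite{GRW} proved the bound for convex solutions, and for star-shaped solutions when $k=2$; see also Spruck--Xiao \cite{SX}. Ren--Wang settled $k=n-1$ in \cite{RW1} and $k=n-2$ in \cite{RW2}, and Lu--Tsai \cite{LT} simplified the first of these cases. Yan \cite{Yan} then covered the range $n/2\le k<n$ by means of a concavity inequality for $\sigma_k$. Yang \cite{Yang} gave another proof for $n<2k$. These results on non-convex solutions assume that $M$ is star-shaped and $f\in C^2$. The companion question for the Hessian equation $\sigma_k(D^2u)=f(x,u,Du)$ was recently answered for all $k$ and $f\in C^2$ by Ren--Wang--Yin \cite{RWY}, using divergence identities for the Newton tensors of $D^2u$. To our knowledge, the question for hypersurfaces has remained open for $3\le k<n/2$.

For less regular data, the model is the Monge--Amp\`ere equation. There one has the $C^{1,\alpha}$ and $C^{2,\alpha}$ estimates of Caffarelli \cite{Ca90,Ca91} and the estimate of Wang \cite{Wa} for Dini data. H\"older data were treated by Chen--Zhou--Zhu \cite{CZZ} for the $2$-Hessian equation, and by Lyu \cite{Lyu} for the Dirichlet problem for $k$-Hessian equations. Hung--Liu--Trudinger \cite{HLT} obtained interior estimates with Dini data for the $2$-Hessian and Monge--Amp\`ere equations from a three-point maximum principle.

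We express the $C^1$ bound on $M$ as follows.
\begin{itemize}
\item[(H1)] $M\subset B_L(0)$, and there is a vector field $E$ on $\R^{n+1}$ such that $|E|\le L$, $\operatorname{Lip}E\le L$, and $E\cdot\nu\ge1$ on $M$.
\end{itemize}
If $M$ is star-shaped with $X\cdot\nu\ge c_0>0$, one takes $E=X/c_0$, truncated outside a ball. More generally, if $\Omega$ is a Lipschitz domain, one obtains $E$ by patching the vertical directions of the charts with a partition of unity. In that case $L$ depends only on $n$, $\max_M|X|$, and the size and slope of the charts.

By a \emph{modulus} we mean a continuous, nondecreasing, concave function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. Our hypotheses on $f$ involve only its values along $M$.
\begin{itemize}
\item[(H2)] $0<f_0\le f(x,\nu(x))\le f_1$ for all $x\in M$.
\item[(H3)] For some modulus $\omega$ with $\int_0^1\omega(s)\,ds/s<\infty$ and all $x,y\in M$,
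\[
 |f(x,\nu(x))-f(y,\nu(y))|\le\omega\bigl(|x-y|+|\nu(x)-\nu(y)|\bigr).
\]
\end{itemize}

The restriction on $k$ in \cite{Yan} comes from the third-order terms that appear when \eqref{eq:main} is differentiated twice. We avoid them by working with Borel probability measures $\mu$ on $M$. Put
\[
 X_\mu=\int y\,d\mu(y),\qquad \Var\mu=\int|y-X_\mu|^2\,d\mu(y),\qquad d(X)=\dist(X,M).
\]
Trivially $\Var\mu\ge d(X_\mu)^2$. Our key inequality lowers the exponent.

\begin{theorem}\label{thm:var}
Let $1\le k\le n$, and let $M$ be a $k$-convex solution of \eqref{eq:main} satisfying \textup{(H1)} and \textup{(H2)}. Let $\mu$ be a probability measure on $M$ with $X_\mu\in\Omega$.
\begin{enumerate}
\item[(i)] There are $c_*=c_*(n,k,L)\in(0,1/4)$ and $c=c(n,k,L,f_0,f_1)>0$ such that
\[
 \Var\mu\ge c\,d(X_\mu)^{2/(1+\alpha_0)},\qquad \alpha_0:=c_*f_0/f_1.
\]
\item[(ii)] If \textup{(H3)} also holds, then $\Var\mu\ge c\,d(X_\mu)$ with $c=c(n,k,L,f_0,f_1,\omega)>0$.
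\end{enumerate}
\end{theorem}

Applied to measures with two atoms, this gives our main result.

\begin{theorem}\label{thm:curv}
Let $1\le k\le n$, and let $M$ be a $k$-convex solution of \eqref{eq:main} satisfying \textup{(H1)--(H3)}. Then
\[
 \max_{X\in M,\ 1\le i\le n}|\kappa_i(X)|\le C(n,k,L,f_0,f_1,\omega).
\]
\end{theorem}

The estimate fails for every modulus that violates the Dini condition (Proposition~\ref{prop:dini}). For $k<n$ it also fails without the field $E$, even if $f$ is smoothly close to a constant (Proposition~\ref{prop:neck}). With no control of the continuity of $f$ we still have the following.

\begin{theorem}\label{thm:holder}
Let $1\le k\le n$, and let $M$ be a $k$-convex solution of \eqref{eq:main} satisfying \textup{(H1)} and \textup{(H2)}. Then
\[
 |\nu(x)-\nu(y)|\le C(n,k,L,f_0,f_1)\,|x-y|^{\alpha_0}\qquad\text{for all }x,y\in M.
\]
\end{theorem}

In particular, \cite[Theorem~1.2]{Yan} extends to the whole range of $k$, with one derivative of $f$ in place of two.

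\begin{corollary}\label{cor:C1}
Let $2\le k\le n$, and let $M$ be a $k$-convex solution of \eqref{eq:main} satisfying \textup{(H1)}. Suppose that $f$ is $C^1$ on some neighborhood $\Gamma$ of the unit normal bundle of $M$. Then $\max_M|\kappa|$ is bounded in terms of $n$, $k$, $L$, $\inf_\Gamma f$ and $\sup_\Gamma(|f|+|Df|)$.
\end{corollary}

To prove Theorem~\ref{thm:var}, we minimize the ratio of $\Var\mu$ to a function of the depth of $X_\mu$, the depth being measured along $E$ from a point $x\in M$. The first variation shows that a minimizer is supported on an inscribed sphere, of radius $\rho$ say. The second variation attaches to each point $y$ of the support an operator $A_y$ on $\R^{n+1}$ with eigenvalues $1,\rho\kappa_1(y),\dots,\rho\kappa_n(y)$. Tangential variations show that $\rho h_x$ essentially dominates the average of the compressions of the $A_y$ to a fixed hyperplane. A transversal variation shows that the eigenvector for the eigenvalue $1$ is, on average, not normal to this hyperplane. Compression then increases $\sigma_k$ by more than the equation permits, unless the minimal ratio is bounded below.

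Several earlier ideas enter this argument. Maximum principles for inscribed balls are due to Andrews \cite{An} and Andrews--Langford--McCoy \cite{ALM}. Three-point maximum principles for second differences appear in Ishii--Lions \cite{IL}, and their use for Dini data in \cite{HLT} is the closest precedent for our method. Minimizing the variance at a fixed barycenter amounts to taking a convex envelope, a device used for elliptic equations by Alvarez--Lasry--Lions \cite{ALL}. Finally, the constant $a$ in \eqref{eq:adm} below plays the role of the constant that is subtracted from a component of $\nu$ in classical test functions, as in \cite{SUW}.

Section~\ref{sec:prelim} sets up the extremal problem, and Section~\ref{sec:var} computes its variations. Section~\ref{sec:comp} studies compressions and proves Theorem~\ref{thm:var}. Section~\ref{sec:appl} contains the remaining proofs and the two examples.

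\section{Preliminaries and the Extremal Problem}\label{sec:prelim}

Put $F=\sigma_k^{1/k}$, and let $(\lambda|i)$ denote $\lambda$ with its $i$-th entry removed. We apply $\sigma_j$, $F$ and $\Gamma_k$ to symmetric operators through their eigenvalues. We use the following standard facts; see \cite{CNS3}. The symmetric operators in $\Gamma_k$ form an open convex cone on which $F$ is concave. Adding a positive semidefinite operator preserves this cone and does not decrease $F$. If $\lambda\in\Gamma_k$, then $\sigma_{j-1}(\lambda|i)>0$ for $1\le j\le k$.

\begin{lemma}\label{lem:sigma}
Let $\lambda\in\Gamma_k$ with $\max_i\lambda_i\le1$, and put $P_i=\sigma_{k-1}(\lambda|i)$. Then $|\lambda_i|\le n$, and there is $c=c(n,k)>0$ such that
\begin{enumerate}
\item[(i)] $P_i\ge c\min\{\sigma_k(\lambda)/\delta,\ \delta^{k-1}\}$ if $\lambda_i\le\delta$ and $0<\delta\le1$;
\item[(ii)] $P_i\ge c\,\sigma_k(\lambda)$;
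\item[(iii)] $P_i\ge|\lambda_i|^{k-1}$ if $\lambda_i<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bound $|\lambda_i|\le n$ follows from $\sigma_1>0$. The rest is trivial for $k=1$, so let $k\ge2$. Maclaurin's inequality, applied when $\sigma_k(\lambda|i)>0$, gives
\[
 \sigma_k(\lambda)=\lambda_iP_i+\sigma_k(\lambda|i)\le\bigl(\delta+CP_i^{1/(k-1)}\bigr)P_i .
\]
Thus either $CP_i^{1/(k-1)}\ge\delta$ or $\sigma_k(\lambda)\le2\delta P_i$. This is (i), and $\delta=1$ gives (ii). For (iii), iterate the relation $\sigma_j(\lambda|i)=\sigma_j(\lambda)+|\lambda_i|\sigma_{j-1}(\lambda|i)\ge|\lambda_i|\sigma_{j-1}(\lambda|i)$ for $1\le j\le k-1$.
\end{proof}

We replace $E$ by twice its mollification at scale $1/(2L)$ and enlarge $L$. We may then assume that $E$ is smooth, that $E\cdot\nu\ge1$ on $M$, and that $|E|,|DE|,|D^2E|\le L$. Fix
\[
 a=\frac18,\qquad \tau_0=\frac1{16L^2}.
\]

\begin{lemma}\label{lem:cone}
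If $x\in M$, $|V-E(x)|\le1/2$ and $0<s\le\tau_0$, then $x-sV\in\Omega$ and $x+sV\notin\overline\Omega$.
\end{lemma}

\begin{proof}
Suppose $y=x+sV\in M$ with $|s|\le\tau_0$. Then $|V-E(y)|\le1/2+2L^2\tau_0<1$, so $V\cdot\nu(y)>0$. Thus the segment passes transversally from the inside to the outside each time it meets $M$. It therefore meets $M$ only at $s=0$.
\end{proof}

Let $\mu$ be a probability measure on $M$, let $x\in M$ and let $0<\tau\le\tau_0$. We call the triple $(\mu,x,\tau)$ \emph{admissible} if
\begin{equation}\label{eq:adm}
 |X_\mu+\tau E(X_\mu)-x|\le a\tau .
\end{equation}

\begin{lemma}\label{lem:depth}
\textup{(i)} If $(\mu,x,\tau)$ is admissible, then $X_\mu\in\Omega$, $d(X_\mu)\ge\tau/4$ and $|X_\mu-x|\le2L\tau$.

\textup{(ii)} If $X_\mu\in\Omega$ and $d(X_\mu)\le\tau_0/4$, there is an admissible triple $(\mu,x,\tau)$ with $\tau\ge d(X_\mu)/L$.
\end{lemma}

\begin{proof}
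Write $X=X_\mu$ and $d=d(X)$. In (i) we have $X=x-\tau V$ with $|V-E(X)|\le1/8$. Hence $|V|\le2L$ and $|V-E(x)|\le1/8+2L^2\tau\le1/4$. By Lemma~\ref{lem:cone}, $B_{\tau/4}(X)\subset\Omega$.

In (ii), let $x_0\in M$ be nearest to $X$. Then $X+4dE(X)=x_0+4dV$ with $|V-E(x_0)|\le Ld+1/4\le1/2$, so this point lies outside $\overline\Omega$. Hence $x:=X+\tau E(X)\in M$ for some $\tau\in(0,4d)$, and $L\tau\ge d$.
\end{proof}

A \emph{profile} is a continuous function $\alpha:[0,1]\to[0,1)$. Given a profile, set
\[
 \ell(\tau)=\int_0^\tau(1+\alpha(s))\,ds,\qquad W(\tau)=\exp\Bigl(-\int_\tau^1\frac{ds}{\ell(s)}\Bigr).
\]
Then
\begin{equation}\label{eq:W}
 \tau\le\ell\le2\tau,\qquad W'=\frac W\ell,\qquad W''=-\frac{\alpha W}{\ell^2},\qquad W^2\le\tau .
\end{equation}
Since $\max\alpha<1$, we also have $W^2=o(\tau)$ as $\tau\to0$. A constant profile gives $W=\tau^{1/(1+\alpha)}$.

Let $K>0$ be a constant, to be fixed in Lemma~\ref{lem:tan} in terms of $n$ and $L$. Define $\Lambda\ge0$ by
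\begin{equation}\label{eq:Lambda}
 \Lambda^2=\inf\Bigl\{\frac{\Var\mu}{e^{K|X_\mu|^2}W(\tau)^2}:\ (\mu,x,\tau)\text{ admissible}\Bigr\}.
\end{equation}
By Lemma~\ref{lem:depth}(ii),
\begin{equation}\label{eq:reduce}
 \Var\mu\ge\Lambda^2\,W\bigl(d(X_\mu)/L\bigr)^2\qquad\text{if }X_\mu\in\Omega\text{ and }d(X_\mu)\le\tau_0/4 .
\end{equation}
When $d(X_\mu)>\tau_0/4$, Theorem~\ref{thm:var} follows from $\Var\mu\ge d(X_\mu)^2$. Our task is therefore to bound $\Lambda$ from below for suitable profiles.

\begin{lemma}\label{lem:attained}
The infimum in \eqref{eq:Lambda} is attained, and $\Lambda>0$.
\end{lemma}

\begin{proof}
Every point of $\Omega$ is a barycenter, so admissible triples exist. As $M$ is $C^2$, it has interior tangent balls of some radius $\rho_0=\rho_0(M)>0$. Let $(\mu,x,\tau)$ be admissible and $d=d(X_\mu)$. If $d<\rho_0$, there is a ball $B_{\rho_0}(z)\subset\Omega$ with $|X_\mu-z|=\rho_0-d$, and so
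\[
 \Var\mu=\int|y-z|^2\,d\mu-|X_\mu-z|^2\ge\rho_0d .
\]
This is also true if $d\ge\rho_0$. Hence $\Var\mu\ge\rho_0\tau/4$, and the quotient in \eqref{eq:Lambda} tends uniformly to infinity as $\tau\to0$. For each $\tau_1>0$, the admissible triples with $\tau\ge\tau_1$ form a compact set for the weak topology of measures. The quotient is continuous and positive on this set.
\end{proof}

The radius $\rho_0$ is not used again.

\section{Variations of the Extremal Measure: the Comparison Inequalities}\label{sec:var}

In this section $(\mu,x,\tau)$ is a minimizer in \eqref{eq:Lambda}. Constants $C$ depend only on $n$ and $L$, and constants $C_K$ may also depend on $K$. We assume that $\Lambda\le\Lambda_0$, where $\Lambda_0=\Lambda_0(n,L,K)>0$ will be decreased finitely many times. \emph{None of these constants depends on the profile.}

Put
\[
 X=X_\mu,\qquad w=\sqrt{\Var\mu},\qquad \eps=\tau/w .
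\]
Lemma~\ref{lem:depth} and \eqref{eq:W} give $w\ge\tau/4$ and $w^2\le C_K\Lambda^2\tau$. Therefore
\begin{equation}\label{eq:small}
 \eps\le4,\qquad \tau+w+\frac{w^2}\tau\le C_K\Lambda^2 .
\end{equation}
In particular we may assume $\tau<\tau_0$. When no argument is shown, $\nu$ is evaluated at $x$, the field $E$ and its derivatives at $X$, and $\ell,\alpha$ at $\tau$. Set
\[
 u=E\cdot\nu-a,\qquad J=I+\tau DE,\qquad r=\frac{w^2}{u\ell}.
\]
Since $|X-x|\le2L\tau$, we have $3/4\le u\le L$. Hence $C^{-1}w^2/\tau\le r\le Cw^2/\tau$.

\subsection{The Barrier}

The function $W$ is strictly increasing, so no triple $(\mu,x',\tau')$ with $\tau'>\tau$ is admissible. It follows that $\dist(X+\tau E,M)\ge a\tau$. Thus $x$ is a nearest point of $M$ to $X+\tau E$, and $X+\tau E-x=\pm a\tau\nu$. With the minus sign, the function $t\mapsto|X+tE-x|-at$ would have negative derivative at $\tau$, and $\tau$ could be increased. Hence
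\[
 X+\tau E=x+a\tau\nu,
\]
and that derivative equals $u>0$. The implicit function theorem gives a smooth function $T(X',x')$ near $(X,x)$ such that
\[
 |X'+TE(X')-x'|=aT,\qquad T(X,x)=\tau .
\]
Define $U(X',x')=\Lambda e^{K|X'|^2/2}\,W(T(X',x'))$. Then $U(X,x)=w$, and by the definition of $\Lambda$,
\begin{equation}\label{eq:barrier}
 \Var\mu'\ge U(X_{\mu'},x')^2
\end{equation}
whenever $x'\in M$ and $(X_{\mu'},x')$ is near $(X,x)$.

For $y\in M$ and small $t\in T_yM$, let $y[t]$ be the point of $M$ over $y+t$ in the graph representation of $M$ over its tangent plane at $y$. Uniformly in $y$,
\begin{equation}\label{eq:curve}
 y[t]=y+t-\tfrac12h_y(t,t)\nu(y)+o(|t|^2).
\end{equation}
Given $\xi\in\R^{n+1}$ and $\zeta\in T_xM$, we use dots for derivatives at $s=0$ along $(X+s\xi,\,x[s\zeta])$. Differentiating the equation for $T$ gives
\begin{align*}
 -u\dot T&=J\xi\cdot\nu,\\
 -u\ddot T&=h_x(\zeta,\zeta)+\frac{|(J\xi+\dot TE)^\top-\zeta|^2}{a\tau}+\bigl(2\dot T\,DE\,\xi+\tau D^2E(\xi,\xi)\bigr)\cdot\nu,
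\end{align*}
where $\top$ denotes orthogonal projection onto $T_xM$. Write $q=\dot T/\ell$ and $\mathcal N(\xi,\zeta)=-w\ddot U$. By \eqref{eq:W},
\begin{equation}\label{eq:N}
\begin{split}
 \mathcal N(\xi,\zeta)={}&r\Bigl[h_x(\zeta,\zeta)+\frac{|(J\xi+\dot TE)^\top-\zeta|^2}{a\tau}+\bigl(2\dot T\,DE\,\xi+\tau D^2E(\xi,\xi)\bigr)\cdot\nu\Bigr]\\
 &+w^2\bigl[\alpha q^2-2qKX\cdot\xi-(KX\cdot\xi)^2-K|\xi|^2\bigr].
\end{split}
\end{equation}
At $(X,x)$ the derivative of $U$ in $x'$ along $M$ vanishes, and its gradient in $X'$ is
\begin{equation}\label{eq:p}
 p=w\Bigl(KX-\frac{J^{\mathsf T}\nu}{u\ell}\Bigr),\qquad\text{so that}\qquad |wp+r\nu|\le C_K\tau r .
\end{equation}

\subsection{The First Variation}

Set
\[
 z=X+wp,\qquad \rho=w\sqrt{1+|p|^2}.
\]
By \eqref{eq:small} and \eqref{eq:p},
\begin{equation}\label{eq:rho}
 r\le(1+C_K\tau)\rho\le2\rho,\qquad \rho\le w+2r\le C_K\Lambda^2,\qquad \frac w\rho\le C\eps .
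\end{equation}

\begin{lemma}\label{lem:first}
For every $y\in\supp\mu$ we have $y=z+\rho\nu(y)$ and $\max_i\rho\kappa_i(y)\le1$. Moreover,
\begin{equation}\label{eq:close}
 \int\bigl(|y-x|+|\nu(y)-\nu(x)|\bigr)\,d\mu(y)\le C(\eps+w).
\end{equation}
\end{lemma}

\begin{proof}
Let $y\in M$. The measure $(1-s)\mu+s\delta_y$ has barycenter $X+s(y-X)$ and variance $(1-s)w^2+s(1-s)|y-X|^2$. Differentiating \eqref{eq:barrier} at $s=0^+$, with $x'=x$, gives
\begin{equation}\label{eq:ball}
 |y-X|^2-w^2\ge2w\,p\cdot(y-X),\qquad\text{that is,}\qquad |y-z|\ge\rho .
\end{equation}
Both sides of the first inequality have $\mu$-integral zero, so equality holds on $\supp\mu$. The open ball $B_\rho(z)$ contains $X$ and misses $M$, so it lies in $\Omega$. It touches $M$ at each point of $\supp\mu$, which proves the first assertion.

Next, $\int|y-X|\,d\mu\le w$ and $|X-x|\le2L\tau\le Cw$. On $\supp\mu$ we have $\nu(y)=(y-X)/\rho-wp/\rho$. Since $0\le\rho-w|p|\le w$, \eqref{eq:p} gives $|wp/\rho+\nu(x)|\le w/\rho+C_K\tau$. Finally $C_K\tau=C_Kw\eps\le\eps$ by \eqref{eq:small}. Now \eqref{eq:close} follows from \eqref{eq:rho}.
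\end{proof}

\subsection{The Second Variation}

We equip $\R^{n+1}$ with a second inner product,
\[
 \ip\xi\eta=\xi\cdot\eta+(p\cdot\xi)(p\cdot\eta),\qquad \|\xi\|^2=\ip\xi\xi .
\]
The dot and $|\cdot|$ keep their Euclidean meaning. Let $y\in\supp\mu$. Since $X\in B_\rho(z)$, the vector $y-X$ is transversal to $T_yM$. Let $\Pi_y$ be the projection onto $T_yM$ along $y-X$. Define an operator $A_y$, symmetric for $\ip\cdot\cdot$ and continuous in $y$, by
\begin{equation}\label{eq:A}
 \ip{A_y\xi}\xi=\|\xi\|^2-|\Pi_y\xi|^2+\rho\,h_y(\Pi_y\xi,\Pi_y\xi).
\end{equation}

\begin{lemma}\label{lem:spec}
The eigenvalues of $A_y$ are $1,\rho\kappa_1(y),\dots,\rho\kappa_n(y)$. In particular $\|A_y\|\le n$.
\end{lemma}

\begin{proof}
Put $b=y-X$. Equality in \eqref{eq:ball} gives $\|b\|^2=(w+p\cdot b)^2$. For $t\in T_yM$ we have $t\cdot b=t\cdot(z-X)=w\,p\cdot t$, and so $\ip tb=(p\cdot t)(w+p\cdot b)$. Hence
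\[
 \Bigl\|t-\frac{\ip tb}{\|b\|^2}\,b\Bigr\|^2=\|t\|^2-(p\cdot t)^2=|t|^2 .
\]
Thus $\Pi_y$ maps the $\ip\cdot\cdot$-orthogonal complement of $b$ isometrically onto $(T_yM,|\cdot|)$. For $\xi_1$ in this complement and $\xi=sb+\xi_1$, the form \eqref{eq:A} equals $s^2\|b\|^2+\rho h_y(\Pi_y\xi_1,\Pi_y\xi_1)$. This identifies the eigenvalues. The norm bound follows from Lemmas~\ref{lem:sigma} and~\ref{lem:first}.
\end{proof}

\begin{proposition}\label{prop:second}
Let $\xi:\supp\mu\to\R^{n+1}$ be continuous, with mean $\bar\xi=\int\xi\,d\mu$, and let $\zeta\in T_xM$. Then
\begin{equation}\label{eq:second}
 \mathcal N(\bar\xi,\zeta)\ge\int\ip{A_y\xi(y)}{\xi(y)}\,d\mu(y)-\int\|\xi(y)-\bar\xi\|^2\,d\mu(y).
\end{equation}
\end{proposition}

\begin{proof}
We vary the points of the support and their weights together. Write $\xi(y)=\Pi_y\xi(y)+\gamma(y)(y-X)$ and $\bar\gamma=\int\gamma\,d\mu$. For small $s$, let $\mu_s$ be the image of the probability measure $(1+s(\gamma-\bar\gamma))\mu$ under the map $y\mapsto y_s:=y[s\Pi_y\xi(y)]$. Since $\int(\gamma-\bar\gamma)y\,d\mu=\int\gamma\,(y-X)\,d\mu$, its barycenter is
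\[
 X_s=X+s\bar\xi+O(s^2).
\]
By \eqref{eq:curve}, \eqref{eq:A} and Lemma~\ref{lem:first}, we have $|y_s-z|^2=\rho^2+s^2(\|\xi\|^2-\ip{A_y\xi}\xi)+o(s^2)$, uniformly on $\supp\mu$. Therefore
\[
 \Var\mu_s+|X_s-z|^2=\int|y-z|^2\,d\mu_s=\rho^2+s^2\int\bigl(\|\xi\|^2-\ip{A_y\xi}\xi\bigr)\,d\mu+o(s^2).
\]
The function $U(X',x')^2+|X'-z|^2$ on $\R^{n+1}\times M$ has a critical point at $(X,x)$, with value $\rho^2$. So the $O(s^2)$ term in $X_s$ does not affect its second-order expansion, and
\[
 U(X_s,x[s\zeta])^2+|X_s-z|^2=\rho^2+s^2\bigl(\|\bar\xi\|^2-\mathcal N(\bar\xi,\zeta)\bigr)+o(s^2).
\]
Comparing the two expansions by \eqref{eq:barrier} gives \eqref{eq:second}.
\end{proof}

Let $H=J^{-1}(T_xM)$, the hyperplane on which $\dot T=0$. Let $B_y$ be the compression of $A_y$ to $H$, that is, the symmetric operator on $(H,\ip\cdot\cdot)$ with $\ip{B_y\eta}\eta=\ip{A_y\eta}\eta$. We first apply Proposition~\ref{prop:second} to fields with values in $H$.

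\begin{lemma}\label{lem:tan}
There are $K,c_1>0$, depending only on $n$ and $L$, with the following property. Put $\theta=c_1\eps^2$. Then $\theta\le1$, and for some linear isometry $R:(H,\|\cdot\|)\to(T_xM,|\cdot|)$,
\begin{equation}\label{eq:tan}
 r\,h_x(R\eta,R\eta)\ge\int\ip{(B_y+\theta B_y^2)\eta}\eta\,d\mu(y)\qquad\text{for all }\eta\in H.
\end{equation}
\end{lemma}

\begin{proof}
For $\eta\in H$ we have $p\cdot\eta=wKX\cdot\eta$. By \eqref{eq:small} we may assume $w^2K^2L^2\le\tau$, so that $|\eta|^2\le\|\eta\|^2\le(1+\tau)|\eta|^2$. The singular values of $J:(H,\|\cdot\|)\to(T_xM,|\cdot|)$ thus differ from $1$ by at most $C\tau$. The polar decomposition gives an isometry $R$ with $|R\eta-J\eta|\le C\tau\|\eta\|$.

Fix $\eta\in H$ with $\|\eta\|=1$, and suppose $n\theta\le1/2$. In Proposition~\ref{prop:second} take
\[
 \xi(y)=\eta+\theta B_y\eta,\qquad \zeta=R\eta,
\]
and put $m=(\int\|B_y\eta\|^2\,d\mu)^{1/2}\le n$. Then $\bar\xi\in H$ and $\|\bar\xi-\eta\|\le\theta m\le1/2$. It follows that $1/8\le|\bar\xi|^2\le4$ and $|J\bar\xi-\zeta|\le C(\theta m+\tau)$. Since $\dot T=q=0$, $r/\tau\le C\eps^{-2}$ and $r\tau\le Cw^2$, formula \eqref{eq:N} gives
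\[
 \mathcal N(\bar\xi,\zeta)\le r\,h_x(R\eta,R\eta)+C_0\eps^{-2}\theta^2m^2+(C_0-K/8)w^2,
\]
where $C_0=C_0(n,L)$ is independent of $K$. The right-hand side of \eqref{eq:second} is at least
\[
 \int\ip{B_y\eta}\eta\,d\mu+\bigl(2\theta-(n+1)\theta^2\bigr)m^2 .
\]
Take $K=8C_0$, and take $c_1$ so small that $(16(n+1)+C_0)c_1\le1/2$. As $\eps\le4$, we then have $(n+1)\theta+C_0\eps^{-2}\theta\le1/2$, and \eqref{eq:tan} follows.
\end{proof}

From now on $K$ is fixed, and we write $C$ for $C_K$. The second application of Proposition~\ref{prop:second} uses a constant field transversal to $H$.

\begin{lemma}\label{lem:normal}
There are a vector $v$ and a unit normal $e$ of $H$, with respect to $\ip\cdot\cdot$, such that
\begin{equation}\label{eq:v}
 \ip ve\ge\tfrac12,\qquad \|v-e\|^2\le C(\eps^2+w),\qquad \|v\|\le C,
\end{equation}
and
\begin{equation}\label{eq:normal}
 \int\ip{A_yv}v\,d\mu(y)\le\alpha(\tau)+C\tau .
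\end{equation}
\end{lemma}

\begin{proof}
Let $v=-(\ell/w)J^{-1}(E-a\nu)$, so that $|v|\le C\eps$. For $\xi=v$ and $\zeta=0$ we have $\dot T=\ell/w\le2\eps$ and $q=1/w$. Moreover $Jv+\dot TE=a\dot T\nu$ has no tangential part. By \eqref{eq:N},
\[
 \mathcal N(v,0)\le Cr\eps^2+\alpha+Cw\eps\le\alpha+C\tau,
\]
and \eqref{eq:second} gives \eqref{eq:normal}.

By \eqref{eq:p}, the linear form $\phi(\xi)=(p-wKX)\cdot\xi$ has kernel $H$, and $\phi(v)=1$. Hence $|p\cdot v-1|\le Cw\eps=C\tau$, and $\|v\|^2\le1+C(\eps^2+\tau)$. Choose the sign of $e$ so that $\phi(e)>0$. Since $|\phi(\xi)|\le(1+Cw)\|\xi\|$ and $1=\phi(v)=\ip ve\,\phi(e)$, we get $\ip ve\ge1-Cw$. These bounds and $\tau\le4w$ imply \eqref{eq:v}.
\end{proof}

\section{Compressions and $\sigma_k$: the Bounded and Dini Cases}\label{sec:comp}

\subsection{The Gain under Compression}

For a symmetric operator $A$ we write $A=A^+-A^-$ for its decomposition into positive and negative parts.

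\begin{lemma}\label{lem:comp}
Let $A$ be a symmetric operator on an inner product space of dimension $n+1$, with eigenvalues $1,\lambda_1,\dots,\lambda_n$. Assume $\lambda\in\Gamma_k$ and $\max_i\lambda_i\le1$. Let $e$ be a unit vector and $B$ the compression of $A$ to $e^\perp$. Then $B\in\Gamma_k$, and the following hold with constants depending only on $n$ and $k$.
\begin{enumerate}
\item[(i)] $F(B)\ge F(\lambda)\bigl(1+c(1-\ip{Ae}e)\bigr)$.
\item[(ii)] Let $0<\delta\le1/2$, and let $Q_\delta$ be the spectral projection of $A$ for $(-\infty,\delta]$. Then
\[
 \|Q_\delta e\|^2\le C\Bigl(\delta\,\frac{\sigma_k(B)}{\sigma_k(\lambda)}+\delta^{1-k}\sigma_k(B)\Bigr).
\]
\item[(iii)] For $0<\theta\le1$ we have $\ip{A^-e}e+\theta\|A^-\|\le CF(B+\theta B^2)^{k/(k+1)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda_0=1$. Let $e_0,\dots,e_n$ be corresponding orthonormal eigenvectors, and let $t_i=\ip e{e_i}^2$. Cramer's rule gives, for small $s$,
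\[
 \det(I+sB)=\det(I+sA)\,\ip{(I+sA)^{-1}e}e=\sum_{i=0}^nt_i\prod_{j\ne i}(1+s\lambda_j).
\]
Comparing coefficients and using $\sum t_i=1$, we find
\begin{equation}\label{eq:comp}
 \sigma_j(B)=\sigma_j(\lambda)+\sum_{i=1}^nt_i(1-\lambda_i)\,\sigma_{j-1}(\lambda|i).
\end{equation}
For $j\le k$ the first term is positive and the others are nonnegative. Hence $B\in\Gamma_k$.

We have $\sum_it_i(1-\lambda_i)=1-\ip{Ae}e\in[0,n+1]$. So (i) follows from \eqref{eq:comp} and Lemma~\ref{lem:sigma}(ii) on taking $k$-th roots. By Lemma~\ref{lem:sigma}(i),
\[
 \sigma_k(B)\ge\frac c2\min\Bigl\{\frac{\sigma_k(\lambda)}\delta,\delta^{k-1}\Bigr\}\sum_{\lambda_i\le\delta}t_i,
\]
which gives (ii).

For (iii), put $\Phi=F(B+\theta B^2)$, so that $F(B)\le\Phi\le C$. If $\lambda_i<0$, then \eqref{eq:comp} and Lemma~\ref{lem:sigma}(iii) give
\begin{equation}\label{eq:neg}
 \Phi^k\ge\sigma_k(B)\ge t_i|\lambda_i|^k\ge(t_i|\lambda_i|)^k .
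\end{equation}
Hence $\ip{A^-e}e\le n\Phi\le C\Phi^{k/(k+1)}$. Now suppose $\beta:=\|A^-\|>0$, say $\lambda_n=-\beta$. We claim that $\theta\beta^{k+1}\le C\Phi^k$. As $\theta\le1$, this will complete the proof.

If $t_n\ge\beta/(4n+2)$, the claim follows from \eqref{eq:neg}. Otherwise, the vector $\eta=e_n-\ip{e_n}ee\in e^\perp$ has length at most $1$ and satisfies
\[
 \ip{A\eta}\eta=-\beta+2\beta t_n+t_n\ip{Ae}e\le-\beta+(2n+1)t_n\le-\beta/2 .
\]
So $B$ has an eigenvalue $b\le-\beta/2$. The operator $B+\theta B^2$ dominates the one obtained from $B$ by raising this eigenvalue alone by $\theta b^2$. Lemma~\ref{lem:sigma}(iii), applied to the eigenvalues of $B$, now gives $\Phi^k\ge\theta b^2|b|^{k-1}\ge\theta(\beta/2)^{k+1}$.
\end{proof}

We return to the minimizer of Section~\ref{sec:var}, still assuming $\Lambda\le\Lambda_0$. Lemma~\ref{lem:comp} applies to $A_y$ and $B_y$, with $\lambda=\rho\kappa(y)$ and with the vector $e$ of Lemma~\ref{lem:normal}. Put $\Phi_y=F(B_y+\theta B_y^2)$. By \eqref{eq:tan}, \eqref{eq:rho}, and the monotonicity and concavity of $F$,
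\begin{equation}\label{eq:key}
 \int\Phi_y\,d\mu(y)\le rF(\kappa(x))\le(1+C\tau)\rho F(\kappa(x))\le2\rho f_1^{1/k}.
\end{equation}
Both parts of Theorem~\ref{thm:var} come from comparing \eqref{eq:key} with \eqref{eq:normal}.

\subsection{The Bounded Case}

\begin{proof}[Proof of Theorem~\ref{thm:var}\textup{(i)}]
We use a constant profile $\alpha$, chosen at the end, and we may suppose $\Lambda\le\Lambda_0$. In this proof $C$ depends only on $n,k,L$. We write $o(1)$ for quantities that tend to zero with $\Lambda$, at a rate depending only on $n,k,L,f_0,f_1$. By \eqref{eq:small} and \eqref{eq:rho}, the numbers $\tau$, $w$ and $\rho$ are $o(1)$.

The negative parts of the $A_y$ contribute little to \eqref{eq:normal}. Indeed, $\|v-e\|^2\le C(\theta+w)$ by \eqref{eq:v}, so Lemma~\ref{lem:comp}(iii) gives
\[
 \ip{A_y^-v}v\le2\ip{A_y^-e}e+2\|A_y^-\|\,\|v-e\|^2\le C\Phi_y^{k/(k+1)}+Cw .
\]
By \eqref{eq:key} and Jensen's inequality, $\int\ip{A_y^-v}v\,d\mu=o(1)$.

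Next, by \eqref{eq:key}, the set $S=\{y\in\supp\mu:\Phi_y\le4\rho f_1^{1/k}\}$ has $\mu(S)\ge1/2$. For $y\in S$ we have $\sigma_k(B_y)\le4^k\rho^kf_1$, while $\sigma_k(\rho\kappa(y))\ge\rho^kf_0$. By Lemma~\ref{lem:comp}(ii), the spectral projection $Q_\delta$ of $A_y$ satisfies
\[
 \|Q_\delta e\|^2\le C\delta f_1/f_0+C\delta^{1-k}\rho^kf_1 .
\]
Recall that $\|v\|\le C$. Take $\delta=c_2f_0/f_1$, with $c_2=c_2(n,k,L)\le1/2$ small. Once $\Lambda$ is small enough, we obtain $\|Q_\delta e\|\,\|v\|\le1/4$ on $S$. Then
\[
 \tfrac12\le\ip ve\le\tfrac14+\|(I-Q_\delta)v\|,
\]
and so $\ip{A_y^+v}v\ge\delta/16$ on $S$. Inserting both estimates into \eqref{eq:normal} gives
\[
 \alpha\ge\delta/32-o(1).
\]
The number $\delta$ does not depend on $\alpha$, so we may choose $\alpha=\alpha_0:=\delta/64$. The last inequality then forces $\Lambda\ge\Lambda_1(n,k,L,f_0,f_1)>0$. Since $W(\tau)=\tau^{1/(1+\alpha_0)}$, the assertion follows from \eqref{eq:reduce}.
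\end{proof}

\subsection{The Dini Case}

\begin{proof}[Proof of Theorem~\ref{thm:var}\textup{(ii)}]
Constants $C,c$ may now depend on $n,k,L,f_0,f_1$. Consider first an arbitrary profile for which $\Lambda\le\Lambda_0$. Part (i), applied to the minimizer, gives $w\ge c\tau^{1/(1+\alpha_0)}$. Also $w\le C\sqrt\tau$ by \eqref{eq:small}. With $\beta=\alpha_0/(1+\alpha_0)<1/4$, it follows that
\begin{equation}\label{eq:decay}
 \eps+\sqrt w\le C\tau^\beta .
\end{equation}
By (H2), (H3), \eqref{eq:close} and the concavity of $\omega$,
\[
 \int F(\kappa(y))\,d\mu(y)\ge F(\kappa(x))-C\omega(\tau^\beta).
\]
Since $\Phi_y\ge F(B_y)$ and $\ip{A_ye}e\le1$, inequality \eqref{eq:key} and Lemma~\ref{lem:comp}(i) give
\[
 (1+C\tau)F(\kappa(x))\ge\int F(\kappa(y))\,d\mu+c\int\bigl(1-\ip{A_ye}e\bigr)\,d\mu .
\]
Finally, by Lemma~\ref{lem:normal} and \eqref{eq:decay},
\[
 \int\ip{A_ye}e\,d\mu\le\int\ip{A_yv}v\,d\mu+C\|v-e\|\le\alpha(\tau)+C\tau^\beta .
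\]
These three inequalities combine to give
\begin{equation}\label{eq:dini}
 1-\alpha(\tau)\le\omega_1(\tau),\qquad\text{where }\ \omega_1(s):=C_1\bigl(s^\beta+\omega(s^\beta)\bigr).
\end{equation}
The constant $C_1$ is independent of the profile, and $D:=\int_0^1\omega_1(s)\,ds/s$ is finite by (H3).

For $0<\delta<1$ we now choose the profile
\[
 \alpha(s)=1-\min\{1,\ \delta+\omega_1(s)\}.
\]
If $\Lambda\le\Lambda_0$, then \eqref{eq:dini} forces $\omega_1(\tau)\ge1$. Since $\tau\le C\Lambda^2$, we conclude in all cases that $\Lambda\ge\Lambda_2(n,k,L,f_0,f_1,\omega)>0$, independently of $\delta$.

This profile is nonincreasing, so $\ell(s)\ge s(1+\alpha(s))$. Using $(1+\alpha)(2-\alpha)\ge2$, we get
\[
 \frac2{\ell(s)}\le\frac{2-\alpha(s)}s\le\frac{1+\delta+\omega_1(s)}s .
\]
Hence $W(s)^2\ge e^{-D}s^{1+\delta}$. We insert this into \eqref{eq:reduce} and let $\delta\to0$.
\end{proof}

\section{Applications to Curvature Estimates and Their Sharpness}\label{sec:appl}

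\begin{proof}[Proof of Theorem~\ref{thm:curv}]
Let $y\in M$, and let $t$ be a unit principal direction for the largest principal curvature $\kappa_1(y)>0$. Let $\mu$ give mass $1/2$ to each of $y[st]$ and $y[-st]$. By \eqref{eq:curve},
\[
 \Var\mu=s^2+o(s^2),\qquad X_\mu=y-\tfrac12s^2\kappa_1(y)\nu(y)+o(s^2).
\]
For small $s$ we thus have $X_\mu\in\Omega$ and $d(X_\mu)=\frac12s^2\kappa_1(y)+o(s^2)$. Theorem~\ref{thm:var}(ii) gives $\kappa_1(y)\le2/c$. Since $\sigma_1(\kappa)>0$, we also have $|\kappa_i|\le n\kappa_1$ for all $i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
Fix $x_0\in M$, and take $-E(x_0)$ as the upward direction. At every point of $M\cap B_{1/(4L)}(x_0)$, Lemma~\ref{lem:cone} applies to all $V$ with $|V-E(x_0)|\le1/4$. Hence, in a cylinder of controlled size about $x_0$, the domain $\Omega$ is the region above the graph of a $C^2$ function $\varphi$ with $|D\varphi|\le C$. We work in a smaller cylinder, where the height above the graph is comparable to the distance from $M$. Below, $x$, $y$ and $\xi$ belong to $\R^n$.

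Consider the measure with equal atoms on the graph over $x$ and $x+\xi$. Either its barycenter lies on or below the graph, or Theorem~\ref{thm:var}(i) applies. In both cases
\[
 \varphi(x+\xi)+\varphi(x)-2\varphi(x+\xi/2)\le C|\xi|^{1+\alpha_0}.
\]
So $\varphi_x(\xi):=\varphi(x+\xi)-\varphi(x)-D\varphi(x)\cdot\xi$ satisfies $\varphi_x(\xi)\le2\varphi_x(\xi/2)+C|\xi|^{1+\alpha_0}$. Since $2^j\varphi_x(2^{-j}\xi)\to0$, iteration gives
\begin{equation}\label{eq:semi}
 \varphi_x(\xi)\le C|\xi|^{1+\alpha_0}.
\end{equation}

Mean convexity turns this one-sided bound into the H\"older estimate. Let $(g^{ij})$ be the inverse of $I+D\varphi\otimes D\varphi$. Then $c_0I\le(g^{ij})\le I$ with $c_0>0$ controlled, and $g^{ij}\varphi_{ij}>0$ because $\sigma_1(\kappa)>0$. Let $s=|x-y|$ be small, put $R=4ns/c_0$, and suppose $b:=D\varphi(y)-D\varphi(x)\ne0$. Using \eqref{eq:semi} at $x$ and at $y$, we get
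\[
 \varphi_x(\xi)\le\min\{0,b\cdot\xi\}+|b|s+CR^{1+\alpha_0}\qquad\text{for }|\xi|\le R .
\]
With $t=b\cdot\xi/(|b|R)$, define
\[
 Q(\xi)=|b|R\Bigl[\frac{t-t^2}2+\frac{c_0}{2n}\Bigl(\frac{|\xi|^2}{R^2}-1\Bigr)\Bigr].
\]
Then $g^{ij}Q_{ij}\le0$ and $Q(0)=-2|b|s$, and $Q\ge\min\{0,b\cdot\xi\}$ on $|\xi|=R$. The maximum principle yields
\[
 0=\varphi_x(0)\le-2|b|s+|b|s+CR^{1+\alpha_0}.
\]
Thus $|b|\le Cs^{\alpha_0}$. This proves the estimate for nearby points of $M$, and for the others it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:C1}]
In the charts above, let $\tilde f$ denote the function $f(X,\nu(X))$. As $k\ge2$, we have $|\kappa|\le\sigma_1(\kappa)$, and so $|D\tilde f|\le C(1+\sigma_1(\kappa))$. Moreover $\sigma_1(\kappa)$ is the divergence of $D\varphi/\sqrt{1+|D\varphi|^2}$, which is bounded in $C^{\alpha_0}$ by Theorem~\ref{thm:holder}. The divergence theorem gives $\int_{B_s}|D\tilde f|\le Cs^{n-1+\alpha_0}$ on small balls. By Morrey's lemma \cite[Theorem~7.19]{GT}, this implies $\operatorname{osc}_{B_s}\tilde f\le Cs^{\alpha_0}$. Hence (H3) holds with $\omega(s)=Cs^{\alpha_0}$, and Theorem~\ref{thm:curv} applies.
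\end{proof}

We finish by showing that the hypotheses of Theorem~\ref{thm:curv} are needed.

\begin{proposition}\label{prop:dini}
Let $1\le k\le n$, and let $\omega$ be a modulus with $\int_0^1\omega(s)\,ds/s=\infty$. For every $N$ there is a smooth closed $k$-convex hypersurface $M\subset B_2(0)$ with $X\cdot\nu\ge1/2$ and $\max_M|\kappa|\ge N$, on which $f:=\sigma_k(\kappa)$ satisfies
\[
 \Bigl|f-\binom nk\Bigr|\le\frac12,\qquad |f(X)-f(X')|\le\omega(|X-X'|).
\]
\end{proposition}

\begin{proof}
The symmetric matrices in $\Gamma_k$ with $\sigma_k=\binom nk$ form a connected unbounded hypersurface. Choose a smooth path $S(t)$, $0\le t\le1$, in it with $S(0)=I$ and $\|S(1)\|\ge N$. Below, $C$ may depend on this path. Let $\chi\in C_c^\infty(B_1)$ satisfy $0\le\chi\le1$, with $\chi=1$ on $B_{1/2}\subset\R^n$.

Fix a small $\delta>0$ and then a large $j_0$. Since $\sum_j\omega(2^{-j})=\infty$, there are finitely many numbers $a_j\in[0,\delta\omega(2^{-j})]$, $j\ge j_0$, whose sum is $1$. The function $t(x)=\sum_ja_j\chi(2^jx)$ equals $1$ near $0$ and vanishes for $|x|\ge2^{-j_0}$. It satisfies $|x|^l|D^lt(x)|\le C\delta\omega(|x|)$ for $l=1,2,3$.

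Near its south pole, replace the unit sphere by the graph of
\[
 \varphi(x)=-\sqrt{1-|x|^2}+\tfrac12\,x\cdot\bigl(S(t(x))-I\bigr)x .
\]
For $|x|\le2^{-j_0}$ we have $|D\varphi|\le C|x|$. In a suitable orthonormal frame the shape operator is $S(t(x))+\mathcal E(x)$, where
\[
 |\mathcal E|+|x|\,|D\mathcal E|\le C\bigl(\delta\omega(|x|)+|x|^2\bigr)\le C\delta\omega(|x|).
\]
The last step holds for large $j_0$, because $\omega(s)\ge\omega(1)s$ on $[0,1]$. Hence the new hypersurface is $k$-convex and $C^1$-close to the sphere. Its shape operator at the pole is $S(1)$.

The function $\hat f=\sigma_k(\kappa)-\binom nk$ vanishes outside the modified cap, and satisfies $|\hat f|+|x|\,|D\hat f|\le C\delta\omega(|x|)$. Let $|y|\le|x|$. If $|x-y|\ge|x|/2$, we use the bound on $\hat f$. Otherwise we use the bound on $D\hat f$ and the monotonicity of $\omega(s)/s$. In both cases $|\hat f(x)-\hat f(y)|\le C\delta\omega(|x-y|)$. The proposition follows for small $\delta$.
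\end{proof}

The second example joins two spheres by a neck of Delaunay type.

\begin{proposition}\label{prop:neck}
Let $1\le k<n$. For small $b>0$ there are smooth closed embedded $k$-convex hypersurfaces $M_b$, contained in a fixed ball, that solve $\sigma_k(\kappa)=f_b(X)$. As $b\to0$, we have $f_b\to\binom nk$ in $C^\infty(\R^{n+1})$ and $\max_{M_b}|\kappa|\to\infty$.
\end{proposition}

\begin{proof}
Write $X=(x,z)\in\R^n\times\R$ and $s=|x|$. Let $0\le\chi\le1$ be smooth, with $\chi=1$ on $[0,1/4]$ and $\chi=0$ on $[1/2,\infty)$. Define $\phi>0$ by
\[
 s^{n-k}\phi(s)^k=s^n+b\chi(s).
\]
For small $b$, the equation $\phi=1$ has exactly one root $s_b$ in $(0,1)$. This root is simple, $\phi<1$ on $(s_b,1)$, and $s_b\to0$ as $b\to0$.

Rotate the curve $z(s)=\int_{s_b}^s\phi/\sqrt{1-\phi^2}$, $s_b\le s\le1$, about the $z$-axis. For $s\ge1/2$ the result lies on a unit sphere. Add the upper half of that sphere and reflect in $\{z=0\}$. This gives a smooth closed hypersurface $M_b$, which converges to two tangent unit spheres as $b\to0$.

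On the part generated by the curve, the principal curvatures are $\phi'$ and, with multiplicity $n-1$, $\phi/s$. Hence
\[
 \sigma_k(\kappa)=\frac1n\binom nk s^{1-n}\bigl(s^{n-k}\phi^k\bigr)'
\]
there. It follows that on all of $M_b$ we have $\sigma_k(\kappa)=f_b(X)$, where
\[
 f_b(X)=\binom nk\Bigl(1+\frac bn\,s^{1-n}\chi'(s)\,\chi(|z|/2)\Bigr).
\]
For small $b$ this is positive. Since $M_b$ is connected and contains spherical caps, it is $k$-convex. At the neck, $\phi/s=1/s_b\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. \textbf{76} (1997), 265--288.

\bibitem{An} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem{ALM} B. Andrews, M. Langford and J. McCoy, \emph{Non-collapsing in fully non-linear curvature flows}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{30} (2013), 23--32.

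\bibitem{Ca90} L. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. \textbf{131} (1990), 135--150.

\bibitem{Ca91} L. Caffarelli, \emph{Some regularity properties of solutions of Monge Amp\`ere equation}, Comm. Pure Appl. Math. \textbf{44} (1991), 965--969.

\bibitem{CNS3} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III: Functions of the eigenvalues of the Hessian}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{CNS4} L. Caffarelli, L. Nirenberg and J. Spruck, \emph{Nonlinear second order elliptic equations, IV: Starshaped compact Weingarten hypersurfaces}, in Current Topics in Partial Differential Equations, Kinokuniya, Tokyo, 1986, 1--26.

\bibitem{CZZ} R. Chen, X. Zhou and R. Zhu, \emph{Interior $C^{2,\alpha}$ regularity for the quadratic Hessian equation}, arXiv:2608.29484.

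\bibitem{CY} S.-Y. Cheng and S.-T. Yau, \emph{On the regularity of the solution of the $n$-dimensional Minkowski problem}, Comm. Pure Appl. Math. \textbf{29} (1976), 495--516.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, Berlin, 1983.

\bibitem{GG} B. Guan and P. Guan, \emph{Convex hypersurfaces of prescribed curvatures}, Ann. of Math. \textbf{156} (2002), 655--673.

\bibitem{GLL} P. Guan, J. Li and Y. Y. Li, \emph{Hypersurfaces of prescribed curvature measure}, Duke Math. J. \textbf{161} (2012), 1927--1942.

\bibitem{GLM} P. Guan, C. Lin and X.-N. Ma, \emph{The existence of convex body with prescribed curvature measures}, Int. Math. Res. Not. (2009), 1947--1975.

\bibitem{GRW} P. Guan, C. Ren and Z. Wang, \emph{Global $C^2$-estimates for convex solutions of curvature equations}, Comm. Pure Appl. Math. \textbf{68} (2015), 1287--1325.

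\bibitem{HLT} J.-Y. Hung, J. Liu and N. S. Trudinger, \emph{A new approach to interior estimates for fully nonlinear elliptic equations}, arXiv:2610.15457.

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990), 26--78.

\bibitem{LT} S. Lu and Y.-L. Tsai, \emph{A simple proof of curvature estimates for the $n-1$ Hessian equation}, Proc. Amer. Math. Soc. \textbf{154} (2026), 893--904.

\bibitem{Lyu} Y. Lyu, \emph{Global $W^{2,p}$ and $C^{2,\alpha}$ regularity for the $k$-Hessian equation}, arXiv:2611.24819.

\bibitem{Ni} L. Nirenberg, \emph{The Weyl and Minkowski problems in differential geometry in the large}, Comm. Pure Appl. Math. \textbf{6} (1953), 337--394.

\bibitem{RW1} C. Ren and Z. Wang, \emph{On the curvature estimates for Hessian equations}, Amer. J. Math. \textbf{141} (2019), 1281--1315.

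\bibitem{RW2} C. Ren and Z. Wang, \emph{The global curvature estimate for the $n-2$ Hessian equation}, Calc. Var. Partial Differential Equations \textbf{62} (2023), Paper No.~239.

\bibitem{RWY} C. Ren, Z. Wang and S. Yin, \emph{Global second derivative estimates for $k$-Hessian equations with general right-hand sides}, arXiv:2612.38393.

\bibitem{SUW} W. Sheng, J. Urbas and X.-J. Wang, \emph{Interior curvature bounds for a class of curvature equations}, Duke Math. J. \textbf{123} (2004), 235--264.

\bibitem{SX} J. Spruck and L. Xiao, \emph{A note on starshaped compact hypersurfaces with prescribed scalar curvature in space forms}, Rev. Mat. Iberoam. \textbf{33} (2017), 547--554.

\bibitem{Wa} X.-J. Wang, \emph{Schauder estimates for elliptic and parabolic equations}, Chinese Ann. Math. Ser. B \textbf{27} (2006), 637--642.

\bibitem{Yan} J. Yan, \emph{Global curvature estimates for $\sigma_k$ curvature equations with $k\ge n/2$}, arXiv:2608.25665.

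\bibitem{Yang} F. Yang, \emph{Global curvature estimates for $k$-convex hypersurfaces}, arXiv:2609.15858.

\end{thebibliography}

\end{document}
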